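\documentclass{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Lsp}{{\mathcal L}}
\newcommand{\Rsp}{{\mathcal R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{{\mathbf T}}
\newcommand{\n}{{\mathbf n}}

\title{Endpoint estimates for non-algebraic Radon-like operators of intermediate dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This paper proves boundary and endpoint $L^p$-improving estimates for Radon-like transforms of arbitrary dimension and codimension whose incidence relation is only $C^3$. Under Gressman's nondegeneracy condition, boundedness holds on the whole closed triangle of possible exponents, with at most a logarithmic loss at the nontrivial vertex. The loss is removed when the curvature tensor is stable, which is the generic case in a wide range of dimensions, and for all the explicit curvature conditions in Gressman's 2016 paper on generalized curvature. The previous general results required a polynomial incidence relation at the boundary. The proof replaces the polynomial method by optimal transport.
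\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Perturbed model cases}

This paper concerns the estimates at the boundary of the $L^p$--$L^q$ range for averages over submanifolds which need not be curves or hypersurfaces. In \cite{g16}, Gressman obtained the interior of the range for several such operators. The boundary has since been reached for polynomial families \cite{g23}, but by a method which does not survive even a real-analytic perturbation. The argument given here needs only three derivatives.

The simplest examples are convolutions. Let $\Phi$ be an $\R^\ell$-valued $C^3$ function near a compact set $V\subset\R^d$, let $n:=d+\ell$, and define
\begin{equation} Tf(x):=\int_V f\big(x+(t,\Phi(t))\big)\,dt, \qquad x\in\R^n. \label{conv}\end{equation}

\begin{theorem}\label{modelthm}
The operator \eqref{conv} maps $L^{(n+\ell)/n}(\R^n)$ to $L^{(n+\ell)/\ell}(\R^n)$ if one of the following holds throughout $V$.
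\begin{itemize}
\item $(d,n)=(2,5)$, and the three second derivatives of $\Phi$ are linearly independent.
\item $\Phi$ is a holomorphic map from an open subset of $\C^2$ to $\C^3$ whose three second derivatives are linearly independent over $\C$.
\item $(d,n)=(3,8)$, the second derivatives of $\Phi$ span $\R^5$, and the linear relation $\sum A_{ij}\partial_i\partial_j\Phi=0$ among them has a definite symmetric matrix $A$.
\end{itemize}
\end{theorem}

These are the bounds $L^{8/5}\to L^{8/3}$ in the first two cases and $L^{13/8}\to L^{13/5}$ in the third. Quadratic $\Phi$ give the three convolution models of \cite[Theorem 1]{g16}.

\subsection{Results in geometric form}

Let $\Lsp$ and $\Rsp$ be manifolds of dimensions $n_L$ and $n_R$. Let $\M\subset\Lsp\times\Rsp$ be a $C^3$ submanifold of codimension $\ell\geq1$ whose projections $\pi_L,\pi_R$ are submersions. Their fibers have dimensions $d_L:=n_R-\ell$ and $d_R:=n_L-\ell$, both assumed positive. All three manifolds carry measures of continuous positive density. For compact $\Omega\subset\M$, the inequality of interest is
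\begin{equation} B(f,g):=\int_\Omega (f\circ\pi_L)(g\circ\pi_R)\,d\mu_\M\leq C\|f\|_{L^{q_L}(\Lsp)}\|g\|_{L^{q_R}(\Rsp)} \label{bilinear}\end{equation}
for nonnegative $f,g$. Let $\triangle$ be the closed triangle with vertices $(1,0)$, $(0,1)$, and
\[ (\theta_L,\theta_R):=\left(\frac{n_Rd_R}{n_Ln_R-\ell^2},\frac{n_Ld_L}{n_Ln_R-\ell^2}\right). \]
If $\Omega$ has interior points and $1/q_L+1/q_R\geq1$, then \eqref{bilinear} forces $(1/q_L,1/q_R)\in\triangle$ \cite[Section 1.6]{g16}.

At each point of $\M$, the Lie bracket induces a bilinear map
\[ Q:\ker d\pi_L\times\ker d\pi_R\to T\M/(\ker d\pi_L+\ker d\pi_R), \]
the curvature tensor. A triple $(a,b,c)\in\R^{d_L}\times\R^{d_R}\times\R^\ell$ will be called an {\it admissible weight} if the three spaces have bases $\tau_i,\upsilon_j,\zeta_k$ for which $Q(\tau_i,\upsilon_j)=\sum_kQ_{ijk}\zeta_k$ and
\[ a_i+b_j\leq c_k\quad\mbox{whenever }Q_{ijk}\neq0. \]
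Write $\bar a,\bar b,\bar c$ for the means of the entries, and put $\Gamma:=\bar c-\bar a-\bar b$. The tensor $Q$ is {\it nondegenerate} if $\Gamma\geq0$ for every admissible weight. This is the Hilbert--Mumford form of semistability under $SL_{d_L}\times SL_{d_R}\times SL_\ell$.

\begin{theorem}\label{generalthm}
If $Q$ is nondegenerate at every point of $\Omega$, then \eqref{bilinear} holds whenever $(1/q_L,1/q_R)\in\triangle\setminus\{(\theta_L,\theta_R)\}$. At the remaining vertex, measurable sets $F_L\subset\Lsp$ and $F_R\subset\Rsp$ of positive measure satisfy
\begin{equation} B(\chi_{F_L},\chi_{F_R})\leq C|F_L|^{\theta_L}|F_R|^{\theta_R}\log^C\!\big(2+|F_L|^{-1}+|F_R|^{-1}\big). \label{logbound}\end{equation}
If $Q$ is degenerate at an interior point of $\Omega$, then \eqref{bilinear} fails for all exponents near the vertex.
\end{theorem}

An admissible weight with $\Gamma=0$ will be called {\it critical}. A nondegenerate $Q$ is {\it rigid} if, for each critical weight, all the numbers $|a_i-\bar a|$ and $|b_j-\bar b|$ are equal to one another.

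\begin{theorem}\label{endpointthm}
The inequality \eqref{bilinear} holds on all of $\triangle$, vertex included, if $Q$ is rigid at every point of $\Omega$. The same is true if $\min\{d_L,d_R\}=1$ and $Q$ is nondegenerate at every point of $\Omega$.
\end{theorem}

Section \ref{examplesec} verifies that Theorem \ref{endpointthm} covers the following cases.
\begin{itemize}
\item The curvature hypotheses of Theorems 2 and 3 of \cite{g16}. Both theorems therefore hold on the closed triangle, with real analyticity weakened to $C^3$.
\item Every {\it stable} $Q$, meaning one with closed orbit and finite stabilizer. Let $d_1\leq d_2\leq d_3$ be the numbers $d_L,d_R,\ell$ in increasing order. By Derksen, Makam, and Walter \cite[Theorem 1.5]{dmw}, the stable tensors contain a nonempty Zariski-open set whenever $d_1\geq3$ and $d_3\leq(d_1-1)d_2$. Their Theorem 1.4 lists all dimensions with this property.
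\end{itemize}
Gressman \cite{g23} suggested that nondegeneracy alone should give the vertex estimate for smooth $\M$. Theorem \ref{endpointthm} confirms this in the cases above, but the full statement is not proved here. For the remaining nondegenerate tensors, such as $Q(\tau,\upsilon)=(\tau^1\upsilon^1,\ldots,\tau^d\upsilon^d)$ with $d\geq2$, the present method leaves the logarithm in \eqref{logbound}.

\subsection{Background}

For smooth families of hypersurfaces, the endpoint theory goes back to Littman \cite{littman} and to the rotational curvature of Phong and Stein \cite{ps}. For curves, Christ's method of refinements \cite{christ} led to the theorem of Tao and Wright \cite{tw}, which is sharp up to the boundary, and to the endpoint bounds of Christ, Dendrinos, Stovall, and Street \cite{cdss} for polynomial-like families. Model surfaces of intermediate dimension were studied by Ricci \cite{ricci} and Oberlin \cite{oberlin}.

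After \cite{g16}, Gressman used Guth's visibility lemma \cite{guth} to obtain Kakeya--Brascamp--Lieb inequalities and a testing criterion for algebraic incidence relations \cite{g21,g22}; see also \cite{g24}. The closest predecessor of this paper is \cite{g23}. It identifies the nondegeneracy condition and proves \eqref{bilinear} on all of $\triangle$ for polynomial graphs, and in the interior of $\triangle$ for $C^\infty$ families. The condition there is phrased using Newton diagrams. For smooth $\M$ it agrees with the one above, since each characterizes local boundedness arbitrarily near the vertex. In particular, the negative part of Theorem \ref{generalthm} is due to Gressman in the smooth case. Smooth families are treated in \cite{g23} by polynomial approximation, which loses the boundary because the constants grow with the degree. The same gap between the algebraic and smooth cases appears in Rose's recent multilinear theorem \cite{rose}.

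Several of the tools below are borrowed. The passage to entropy is the duality of Carlen and Cordero-Erausquin \cite{cc}. Brenier maps were applied to Brascamp--Lieb inequalities by Barthe \cite{barthe} and to determinant inequalities for divergence-free tensors by Serre \cite{serre}. Those arguments suggested Section \ref{onesec}. Related Kakeya-type inequalities without algebraic hypotheses appear in work of De Philippis and Pigati \cite{dp}. The use of fields of ellipsoids, tested against $Q$ by a Hilbert--Mumford argument, follows \cite{g22,g23}.

\subsection{Approach and organization}

The polynomial method attaches a field of ellipsoids to a set and controls its restriction to each fiber by B\'ezout's theorem. Here that field is the Hessian of a Lipschitz convex function. Its restriction to any $C^2$ submanifold has bounded Monge--Amp\`ere mass, and this fact replaces B\'ezout's theorem.

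One convex function is efficient only for fibers which cross at angles of one particular size. Section \ref{geomsec} therefore builds a potential for each dyadic angle. Its main point is a telescoping determinant inequality which combines the different angles. Section \ref{reductionsec} brings in the curvature and bounds the total loss by the cost of specifying which angles occur. This proves Theorem \ref{generalthm}. Section \ref{appsec} shows that this cost is bounded for a near-extremizer when $Q$ is rigid, and then treats the examples. The rest of the introduction sets up the entropy formulation and proves necessity.

\subsection{Entropy formulation}

By compactness, it suffices to work near one point of $\M$. Choose coordinates $x=(u,z)\in\R^{d_R}\times\R^\ell$ on $\Lsp$ and $y=(t,s)\in\R^{d_L}\times\R^\ell$ on $\Rsp$ in which this point is the origin and $\M$ is tangent to $\{s=z\}$. Then $\M$ is both a graph $s=\phi(x,t)$ and a graph $z=\phi^*(y,u)$. Up to an irrelevant sign, the curvature tensor at the origin is $Q=\partial_t\partial_u\phi(0)$.

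Let $U$ be the part of $\M$ where $|x|,|y|\leq\eps$, with the measure $dx\,dt$. If $(x,y)$ and $(x',y)$ are points of $\M$ within $O(\eps)$ of the origin, then $|z'-z|=O(\eps|u'-u|)$, and hence
\begin{equation} \Delta:=\partial_t\phi(x',t)-\partial_t\phi(x,t)=Q(\cdot,u'-u)+O(\eps|u'-u|). \label{chord}\end{equation}
The small number $\eps$ will be chosen in terms of $\phi$. Constants $C$, and those implicit in $\lesssim$, depend only on $\phi$ and $\eps$. Logarithms are to base $2$.

Throughout, $m=(x,y)$ is a random point of $U$ with a bounded density $\rho$. Let $\rho_L,\rho_R$ be the densities of $x,y$. Differential entropy is denoted by $h$, so that $h(m)=-\E\log\rho$, and discrete entropy by $H$. Define the integrable random variables
\[ \alpha:=\log\frac{\rho_L}{\rho},\quad \beta:=\log\frac{\rho_R}{\rho},\quad \nu:=\log\frac{\rho}{\rho_L\rho_R},\quad \delta:=\frac{\alpha}{d_L}+\frac{\beta}{d_R}-\frac{\nu}{\ell}. \]
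Both $\E\alpha=h(t\,|\,x)$ and $\E\beta=h(u\,|\,y)+O(1)$ are bounded above. The quantity to be estimated is
\begin{equation} D:=\E\delta=\sigma h(m)-\sigma_Lh(x)-\sigma_Rh(y), \label{defect}\end{equation}
where $\sigma_L:=\frac1{d_L}+\frac1\ell$, $\sigma_R:=\frac1{d_R}+\frac1\ell$, and $\sigma:=\sigma_L+\sigma_R-\frac1\ell$. Note that $(\theta_L,\theta_R)=(\sigma_L,\sigma_R)/\sigma$.

\begin{lemma}\label{duality}
If $h(m)\leq h(x)/q_L+h(y)/q_R+C$ for every such $m$, then \eqref{bilinear} holds with $\Omega=U$. In particular, the vertex estimate follows from a uniform bound $D\leq C$.
\end{lemma}
\begin{proof}
One may assume that $f,g$ are bounded and that $B:=\int_Uf(x)g(y)\,dx\,dt>0$. Taking $\rho=fg/B$ gives $\log B=h(m)+\E\log f+\E\log g$. By Jensen's inequality, $h(x)/q_L+\E\log f\leq\log\|f\|_{q_L}$, and likewise for $g$.
\end{proof}

\subsection{Sharpness}

Suppose $(a,b,c)$ is admissible and $\Gamma<0$. Use the corresponding bases as coordinates, and replace $z$ by $\phi(x,0)$ and $s$ by $s-\phi(0,t)$. Then
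\[ \phi=z+Q(t,u)+O\big(|t||z|+|t||u|(|t|+|u|)\big). \]
Subtract a large number $L$ from each $a_i$ and $b_j$, and $2L$ from each $c_k$. This preserves admissibility and $\Gamma$. For large $R$, the box $|t^i|\leq R^{a_i}$, $|u^j|\leq R^{b_j}$, $|z^k|\leq R^{c_k}$ lies in $U$, and $|s^k|\lesssim R^{c_k}$ on it. Its projections $F_L,F_R$ therefore satisfy
\[ B(\chi_{F_L},\chi_{F_R})\gtrsim R^{-\Gamma/\sigma}|F_L|^{\theta_L}|F_R|^{\theta_R}. \]
A positive power of $R$ persists for nearby exponents. This proves the last assertion of Theorem \ref{generalthm}.

\section{Convex potentials and the incidence geometry}\label{geomsec}

No curvature hypothesis is used in this section. The value of a quadratic form $A$ on a vector $\tau$ is written $A[\tau]$.

\subsection{Potentials at one scale}\label{onesec}

If $\Psi$ is $C^2$ and convex on a convex domain, then $\nabla\Psi$ is injective on the set where $D^2\Psi$ is invertible. Consequently
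\begin{equation} |\nabla\Psi|\lesssim1\quad\Longrightarrow\quad\int\det D^2\Psi\lesssim1. \label{mass}\end{equation}

\begin{lemma}\label{potential}
Let $f$ be a bounded probability density supported in a fixed ball of $\R^n$. There is a smooth function $\psi$ on $\R^n$ with $D^2\psi>0$, $|\nabla\psi|\leq2$, and $\int f^2/\det D^2\psi\leq C$, where $C$ depends only on the ball.
\end{lemma}
\begin{proof}
Transport $f$ to the uniform measure on the unit ball $B_1$. The theorems of Brenier and McCann \cite[Theorems 2.12 and 4.8]{villani} give a convex $1$-Lipschitz function $\psi_0$ with $\det D^2\psi_0=|B_1|f$ almost everywhere on $\{f>0\}$. Here $D^2\psi_0$ is the absolutely continuous part of the distributional Hessian. Let $\psi$ be a mollification of $\psi_0$ plus $(1+|\cdot|^2)^{1/2}$. On the fixed ball, $\det D^2\psi$ is bounded below. The mollified Hessians converge to $D^2\psi_0$ almost everywhere, so dominated convergence gives the claim for a sufficiently fine mollification.
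\end{proof}

\subsection{Potentials at all scales}

A {\it scale distribution} is a sequence $p=(p_r)_{r\geq0}$ with $\sum p_r=1$, $p_0\geq\frac12$, and $\inf_r(1+r)^2p_r>0$. Constants never depend on $p$ or on the law of $m$. The {\it scale} of two distinct points $(x,y),(x',y)$ of $U$ is the integer $r\geq0$ with $2^{-r-1}<|x-x'|\leq2^{-r}$. Thus $r=-\log|u-u'|+O(1)$.

\begin{lemma}\label{forms}
Fix $m$ and $p$. On a subset of $U$ of probability one, there are measurable fields of positive definite forms $G$ on $\R^{d_L}$ and $K$ on $\R^\ell$, and a function $W\geq0$ with $\E W\lesssim1$, with the following properties.
\begin{enumerate}
\item[(a)] For fixed $x$, $G$ is an increasing limit of fields each dominated by the Hessian of a convex $C^2$ function of $t$ on $\{|t|\leq\eps\}$ with gradient $O(1)$.
\item[(b)] $\log\det G\leq-\alpha+W$ and $\log\det G+\log\det K\geq-\alpha-\nu-W$.
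\item[(c)] If $m=(x,y)$ and $m'=(x',y)$ have scale $r$, and $\Delta$ is as in \eqref{chord}, then
\[ K(m)[\Delta\tau]\leq p_r^{-d_L-5}\,2^{-r}\,G(m')[\tau]\quad\mbox{for all }\tau\in\R^{d_L}. \]
\item[(d)] $G^{-1}$ and $K$ are bounded, with bounds that may depend on the law of $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a dyadic grid in $x$-space such that $\{|x|\leq\eps\}$ lies in one unit cube. Only cubes $I$ of positive probability and side $2^{-r}\leq1$ will be used. For each, pick $x_I\in I$ with $|x_I|\leq\eps$, let $\rho_I$ be the density of $y$ given $x\in I$, and set
\[ \Theta_I(t,s):=\big(t,\,2^r(s-\phi(x_I,t))\big),\qquad \gamma_{I,x}(t):=2^r\big(\phi(x,t)-\phi(x_I,t)\big). \]
Thus $\Theta_I$ sends the fiber over $x$ to the graph of $\gamma_{I,x}$. Because $\phi\in C^3$, one has $\|\gamma_{I,x}\|_{C^2}\lesssim1$ when $\operatorname{dist}(x,I)\leq2^{-r}$.

Apply Lemma \ref{potential} to the density of $\Theta_I(y)$ given $x\in I$, and call the result $\psi_I$. At a point $(x,y)\in\M$, write $H_I:=D^2\psi_I(\Theta_Iy)$ and define
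\[ P_I[\tau]:=H_I[(\tau,\gamma_{I,x}'\tau)],\qquad K_I[\zeta]:=2^r\min_\tau H_I[(\tau,\gamma_{I,x}'\tau+\zeta)]. \]
When $I$ is the cube of side $2^{-r}$ containing $x$, these forms will be written $P_r$ and $K_r$. Since $2^{-r}K_r$ is a Schur complement, $\det P_r\det K_r=2^{r\ell}\det H_I$. The Jacobian of $\Theta_I$ is $2^{r\ell}$, so Lemma \ref{potential} gives
\begin{equation} \E X_r\lesssim1,\qquad X_r:=\frac{\rho_I(y)}{\det P_r\det K_r}. \label{xr}\end{equation}

{\it The form $G$.} Put
\[ G:=\sum_rp_r\sum_IP_I, \]
where $I$ runs over the $O(1)$ cubes of side $2^{-r}$ within distance $2^{-r}$ of $x$. For such a cube, the function $t\mapsto\psi_I(t,\gamma_{I,x}(t))+C|t|^2$ has bounded gradient and Hessian at least $P_I$. This proves (a). By \eqref{mass}, $\int\det G\,dt\lesssim1$ for each $x$. Hence $G$ is almost surely finite, and
\begin{equation} \E\,[2^\alpha\det G]\lesssim1. \label{gbound}\end{equation}

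{\it Comparison of two scales.} Let $r<r'$, and let $I\supset J$ be the cubes of sides $2^{-r}$ and $2^{-r'}$ containing $x$. The claim is that
\begin{equation} \E X_{rr'}\lesssim1,\qquad X_{rr'}:=\frac{\det P_r\,\det(K_r+K_{r'})}{\rho_J(y)}. \label{xrr}\end{equation}
Fix $J$, and set $\vartheta:=2^{r-r'}$ and $\gamma_0:=\gamma_{I,x_J}$. On $\{|t|\leq\eps\}\times\R^\ell$, consider
\[ \Psi(t,\tilde s):=\psi_I(t,\tilde s)+\vartheta\,\psi_J\Big(t,\frac{\tilde s-\gamma_0(t)}{\vartheta}\Big)+C|t|^2. \]
Its gradient is $O(1)$ uniformly in $\vartheta$. The term of its Hessian involving $\gamma_0''$ is $O(1)$ and acts only on the $t$ variables, so the last summand absorbs it. In particular, $\Psi$ is convex. Since $\gamma_{I,x}-\gamma_0=\vartheta\gamma_{J,x}$, at the point $\Theta_Iy$ one has
\begin{align*}
D^2\Psi[(\tau,\gamma_{I,x}'\tau+\zeta)]&\geq H_I[(\tau,\gamma_{I,x}'\tau+\zeta)]+\vartheta H_J[(\tau,\gamma_{J,x}'\tau+\zeta/\vartheta)]\\
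&\geq H_I[(\tau,\gamma_{I,x}'\tau+\zeta)]+2^{-r}K_{r'}[\zeta].
\end{align*}
The last form restricts to $P_r$ on $\zeta=0$ and has Schur complement $2^{-r}(K_r+K_{r'})$. Therefore
\[ \det P_r\,\det(K_r+K_{r'})\leq2^{r\ell}\det D^2\Psi(\Theta_Iy). \]
For fixed $J$ the right side depends only on $y$, and its integral is $O(1)$ by \eqref{mass}. This proves \eqref{xrr}.

{\it Telescoping.} For positive definite matrices $S,N$, the ratio $\det(S+N)/\det S$ decreases as $S$ increases. So if $S\geq K_r^{-1}$ and $r<r'$, then
\[ \frac{\det(S+K_{r'}^{-1})}{\det S}\leq\frac{\det(K_r^{-1}+K_{r'}^{-1})}{\det K_r^{-1}}=\frac{\det(K_r+K_{r'})}{\det K_{r'}}=X_{rr'}X_{r'}\frac{\det P_{r'}}{\det P_r}. \]
Also $\det K_0^{-1}=X_0\det P_0/\rho_R$. For $0=r_0<\cdots<r_k$, it follows that
\begin{equation} \det\sum_{i=0}^kK_{r_i}^{-1}\leq\frac{X_0\det P_{r_k}}{\rho_R}\prod_{i=1}^kX_{r_{i-1}r_i}X_{r_i}. \label{telescope}\end{equation}
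Let $Z:=1+2^\alpha\det G+\sum p_rX_r+\sum_{r<r'}p_rp_{r'}X_{rr'}$. By \eqref{xr}--\eqref{xrr}, $\E Z\lesssim1$. Pointwise, $X_r\leq Z/p_r$, $X_{rr'}\leq Z/(p_rp_{r'})$, and $P_r\leq G/p_r$. Given any $r_1,\ldots,r_\ell$, apply \eqref{telescope} to their distinct values together with $0$. The result is
\begin{equation} \det\sum_{i=1}^\ell K_{r_i}^{-1}\lesssim Z^{2\ell+1}\,\frac{\det G}{\rho_R}\prod_{i=1}^\ell p_{r_i}^{-d_L-3}. \label{ltuple}\end{equation}

{\it The form $K$.} Define
\[ K^{-1}:=\sum_rp_r^{d_L+4}K_r^{-1}. \]
Expand its determinant in mixed discriminants. The mixed discriminant of $\ell$ positive matrices lies between zero and the determinant of their sum. So \eqref{ltuple} shows that the series converges almost surely and that
\[ \det K^{-1}\lesssim Z^{2\ell+1}\det G/\rho_R. \]
Since $\log\rho_R=-\alpha-\nu$, part (b) holds with $W:=C\log2Z$. Part (d) follows from the terms with $r=0$.

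For (c), let $I\ni x$ have side $2^{-r}$. Both points use the same matrix $H_I$, and $\gamma_{I,x'}'=\gamma_{I,x}'+2^r\Delta$. The definition of $K_r$ therefore gives
\[ K_r(m)[\Delta\tau]\leq2^{-r}P_I(m')[\tau]. \]
Finally, $K\leq p_r^{-d_L-4}K_r$, and $P_I(m')\leq G(m')/p_r$ because $\operatorname{dist}(x',I)\leq2^{-r}$.
\end{proof}

\section{Reduction to estimates along one fiber}\label{reductionsec}

From now on $Q$ is nondegenerate.

\subsection{Consequences of nondegeneracy}\label{linalg}

No nonzero $\upsilon$ satisfies $Q(\cdot,\upsilon)=0$. Otherwise, giving $\upsilon$ weight $1$ and all other basis vectors weight $0$ would make $\Gamma<0$. Similarly, no nonzero $\tau$ satisfies $Q(\tau,\cdot)=0$, and the values of $Q$ span $\R^\ell$.

Fix orthonormal bases $\tau_i$ of $\R^{d_L}$ and $\zeta_k$ of $\R^\ell$. The functionals $\lambda_{ik}(\upsilon):=\zeta_k\cdot Q(\tau_i,\upsilon)$ then span the dual of $\R^{d_R}$. A {\it selection} is a list of pairs $(i_j,k_j)$, $1\leq j\leq d_R$, whose functionals form a basis.

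\begin{lemma}\label{greedy}
For any $a\in\R^{d_L}$ and $c\in\R^\ell$, there is a selection such that $b_j:=c_{k_j}-a_{i_j}$ is nonincreasing in $j$ and $(a,b,c)$ is admissible. Moreover, every admissible weight is within distance $C\Gamma$ of a critical weight.
\end{lemma}
\begin{proof}
Go through the pairs $(i,k)$ in order of increasing $c_k-a_i$, keeping each functional which is independent of those already kept. List the kept pairs in reverse order, and let $\upsilon_j$ be the dual basis. Each $\lambda_{ik}$ is a combination of kept functionals with $b_j\leq c_k-a_i$. Thus $\lambda_{ik}(\upsilon_j)\neq0$ implies $a_i+b_j\leq c_k$.

There are finitely many possible supports of $(Q_{ijk})$, so the admissible weights form a finite union of polyhedral cones. Each cone has finitely many generators, all with $\Gamma\geq0$. Write a weight as a nonnegative combination of generators, and delete those with $\Gamma>0$. What remains is critical, and the deleted part has norm $O(\Gamma)$.
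\end{proof}

For each pair of orthonormal bases there is $\kappa>0$ such that every selection satisfies $\max_j|\lambda_{i_jk_j}(\upsilon)|\geq3\kappa|\upsilon|$. Let the {\it patch} centered at this pair consist of the pairs of orthonormal bases whose vectors are each within $\kappa/(2\|Q\|)$ of the corresponding vectors of the center. By compactness, finitely many patches cover all pairs. Fix these patches, and take $\eps$ so small that the error in \eqref{chord} is at most $\kappa|u'-u|$ for each of them. Then, for any selection at the center of a patch and any two points as in \eqref{chord}, there is an index $j$ such that
\begin{equation} |\zeta'_{k_j}\cdot\Delta\tau''_{i_j}|\geq\kappa|u'-u| \label{robust}\end{equation}
for all pairs $(\tau',\zeta')$ and $(\tau'',\zeta'')$ in the patch. Any $j$ maximizing $|\lambda_{i_jk_j}(u'-u)|$ will do.

\subsection{A one-dimensional entropy inequality}

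\begin{lemma}\label{oned}
Let $m,m'$ be independent and identically distributed. Let $\xi$ be a bounded real function of $m$ with a density of finite entropy, and let $b$ be an integrable function of $m$. Denote their values at $m'$ by $\xi',b'$. Suppose that random variables $v\leq0$ and $\Lambda\geq1$ satisfy
\[ \log|\xi-\xi'|\leq v\leq\tfrac12(b+b')+\Lambda. \]
Then, with an absolute constant $C$,
\[ h(\xi)\leq\tfrac9{10}\E v+C\qquad\mbox{and}\qquad h(\xi)+\tfrac18\E|v-b|\leq\E b+C\,\E\Lambda. \]
\end{lemma}
\begin{proof}
For $b_0\in\R$, let $F(v):=v+\frac1{10}|v-b_0|$. The integral of $2^{-F(\log|\xi-\xi'|)}$ in $\xi$ is an absolute constant. Since $F$ is increasing, Jensen's inequality gives
\begin{equation} h(\xi)\leq\E[F(v)\,|\,m']+C. \label{gibbs}\end{equation}
Taking $b_0=0$ proves the first claim.

Now let $b_0$ be a median of $b$, and put $M:=\E|b-b_0|$ and $S:=\frac12(b+b')+\Lambda-v\geq0$. Then
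\[ F(v)\leq F\big(\tfrac12(b+b')\big)+2\Lambda-\tfrac9{10}S. \]
The law of $m'$ is nonatomic, so its space splits into two events of probability $\frac12$, with $b'\leq b_0$ on the first and $b'\geq b_0$ on the second. Let $\varpi(m')$ equal $\frac32$ on the first and $\frac12$ on the second. Then
\[ \E[\varpi b']=\E b-\tfrac12M,\qquad \E\big[\varpi\,|\tfrac12(b+b')-b_0|\big]\leq\tfrac54M. \]
Averaging \eqref{gibbs} against $\varpi$ yields $h(\xi)\leq\E b-\frac18M-\frac9{20}\E S+C\,\E\Lambda$. It remains to note that $\E|v-b|\leq\E S+M+\E\Lambda$.
\end{proof}

\subsection{The main inequality and proof of Theorem \ref{generalthm}}\label{mainsec}

Fix $m$ and $p$, and take $G,K$ from Lemma \ref{forms}. Write their eigenvalues as $2^{-a_i}$ and $2^{-c_k}$, with $a$ nonincreasing, and choose orthonormal eigenbases measurably. By (d), each $a_i$ is bounded above and each $c_k$ is bounded below. Together with (b), this shows that they are integrable.

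Choose a patch containing the eigenbases, and apply Lemma \ref{greedy} at its center. This produces a selection and an admissible weight $(a,b,c)$, both functions of $m$. Let $\omega=\omega(m)$ record the patch and the selection, so that $\omega$ takes $O(1)$ values. Put $\xi_j:=\lambda_{i_jk_j}(u)/\|Q\|$, using the functionals of the center. For each value of $\omega$ these are linear coordinates for $u$. Hence
\begin{equation} \sum_jh_j\geq\E\beta-C,\qquad h_j:=h(\xi_j\,|\,y,\omega,\xi_1,\ldots,\xi_{j-1}). \label{chain}\end{equation}

Let $m^j$ be a conditionally independent copy of $m$ given $(y,\omega,\xi_1,\ldots,\xi_{j-1})$. Let $r_j$ be the scale of the pair $m,m^j$, and set
\[ v_j:=\log|u(m)-u(m^j)|=-r_j+O(1),\qquad \Lambda_j:=1+\log\frac1{p_{r_j}},\qquad E:=\sum_j\E\Lambda_j. \]
The notation $X\approx Y$ will mean that $\E|X-Y|\lesssim E$.

\begin{lemma}\label{main}
One has $\E r_j\lesssim1+|\E\beta|$, so that $E<\infty$, and
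\[ D\leq CE. \]
If $D\geq0$, then also
\begin{equation} \bar a\approx\alpha/d_L,\qquad \bar c\approx\nu/\ell,\qquad \Gamma\approx0,\qquad b_j(m)\approx v_j\approx b_j(m^j), \label{tight}\end{equation}
and there is a random index $i$, depending on $(m,m^1)$, such that
\begin{equation} a_i(m)\approx a_i(m^1). \label{farend}\end{equation}
\end{lemma}
\begin{proof}
The points $m,m^j$ share $y$, $\omega$, and $\xi_1,\ldots,\xi_{j-1}$. So \eqref{robust} holds for them with some index $j'\geq j$. Let $(i,k):=(i_{j'},k_{j'})$. Apply Lemma \ref{forms}(c) to the $i$-th eigenvector of $G(m^j)$, and retain only the $k$-th eigenvalue of $K(m)$. This gives
\[ 2^{-c_k(m)}\,2^{2v_j}\lesssim p_{r_j}^{-d_L-5}\,2^{v_j}\,2^{-a_i(m^j)}. \]
The two points may be interchanged, and $c_k-a_i=b_{j'}\leq b_j$ at both. Therefore
\begin{equation}\begin{split}
v_j&\leq b_j(m)+a_i(m)-a_i(m^j)+C\Lambda_j,\\
v_j&\leq b_j(m^j)+a_i(m^j)-a_i(m)+C\Lambda_j.
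\end{split}\label{twoends}\end{equation}
Averaging these inequalities shows that Lemma \ref{oned} applies conditionally to $\xi_j$ and $b_j$. Its first conclusion, with \eqref{chain}, gives the bound on $\E r_j$. Its second gives
\begin{equation} \E\beta+\tfrac18\sum_j\E|v_j-b_j|\leq d_R\,\E\bar b+CE. \label{fiber}\end{equation}

By Lemma \ref{forms}(b), the variables
\[ S_1:=d_L\bar a-\alpha+W,\qquad S_2:=\alpha+\nu+W-d_L\bar a-\ell\bar c \]
are nonnegative. In these terms,
\[ \bar b=\bar c-\bar a-\Gamma=\frac\nu\ell-\frac\alpha{d_L}-\Gamma-\frac{S_1+S_2}\ell-\frac{S_1}{d_L}+O(W). \]
Substitution into \eqref{fiber} yields
\[ D+\E\Big[\Gamma+\frac{S_1+S_2}\ell+\frac1{8d_R}\sum_j|v_j-b_j|\Big]\leq CE. \]
Every term in the brackets is nonnegative, so $D\leq CE$. If $D\geq0$, each term has expectation $O(E)$. This gives \eqref{tight}, because $m$ and $m^j$ are exchangeable. Then \eqref{farend} follows from \eqref{twoends} with $j=1$.
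\end{proof}

\begin{proof}[Proof of the positive part of Theorem \ref{generalthm}]
Take $p_r=6\pi^{-2}(1+r)^{-2}$. Lemma \ref{main} and Jensen's inequality give
\begin{equation} D\leq C\log(2+|\E\beta|). \label{logd}\end{equation}
Since $\E\beta\leq C$, it follows that $D+\eta\,\E\beta\leq C_\eta$ for every $\eta>0$. This is the hypothesis of Lemma \ref{duality} at the point $(\sigma_L,\sigma_R+\eta)/(\sigma+\eta)$. These points fill the open edge from the vertex to $(0,1)$. Interchanging $\Lsp$ and $\Rsp$ gives the other edge, and the bounds $\E\alpha,\E\beta\leq C$ give $(1,0)$ and $(0,1)$. Convex combinations cover $\triangle$ without the vertex.

For \eqref{logbound}, let $m$ be uniform on $U\cap(F_L\times F_R)$, and let $B$ be the measure of this set. Then $h(m)=\log B$ and $|\E\beta|\leq|\log B|+C$. So \eqref{logd} gives
\[ B\lesssim|F_L|^{\theta_L}|F_R|^{\theta_R}\log^C(2+1/B). \]
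One may assume $B\geq|F_L|^{\theta_L}|F_R|^{\theta_R}$, and then \eqref{logbound} follows.
\end{proof}

\section{Endpoint estimates and examples}\label{appsec}

\subsection{An auxiliary lemma on near-extremizers}

For $0<\eta<1/(2\ell)$, let $D_\eta:=D+\eta h(m)$. Since $h(m)\leq\E\beta+C$, the estimate \eqref{logd} shows that $D_\eta$ has a finite supremum over all laws. Call $m$ a {\it near-extremizer} if it comes within $1$ of this supremum.

\begin{lemma}\label{expand}
If $m$ is a near-extremizer and $\n$ is a discrete function of $m$ with finite entropy, then, uniformly in $\eta$,
\[ H(\n)\lesssim1+H(\n\,|\,x)+H(\n\,|\,y). \]
\end{lemma}
\begin{proof}
Conditioning on $\n$ lowers $h(m)$ by $H(\n)$. It lowers $h(x)$ by $H(\n)-H(\n\,|\,x)$, and similarly for $h(y)$. By \eqref{defect}, the average of $D_\eta$ over the conditional laws is
\[ D_\eta+(1/\ell-\eta)H(\n)-\sigma_LH(\n\,|\,x)-\sigma_RH(\n\,|\,y). \]
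Each conditional law has bounded density, so this average is at most $D_\eta+1$.
\end{proof}

\subsection{Rigid curvature tensors}

Suppose $Q$ is rigid. It suffices to show that near-extremizers satisfy $D\leq C$ uniformly in $\eta$. Indeed, $h(m)\leq C$, so this bounds $\sup D_\eta$, and letting $\eta\to0$ gives $D\leq C$ for every law. Fix a near-extremizer $m$. One may assume that $D\geq0$.

The construction of Section \ref{mainsec} has a mirror image, with $\Lsp$ and $\Rsp$ interchanged. Its objects are marked with a star. Thus $G^*$ is a form on $\R^{d_R}$ with eigenvalues $2^{-b_j^*}$, and $(a^*,b^*,c^*)$ is admissible for $Q$. Let $E(p):=E+E^*\geq2$ be the total cost of the two constructions for the scale distribution $p$. By Lemma \ref{main}, the goal is to prove that $\inf_pE(p)\lesssim1$.

Put $w:=b_1-\bar b$. Rigidity and Lemma \ref{greedy} give
\begin{equation} a_i=\bar a\pm w+O(\Gamma),\qquad b_j=\bar b\pm w+O(\Gamma). \label{shape}\end{equation}
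Because $a$ and $b$ are nonincreasing, the signs can be fixed in advance: plus for the first half of the indices, rounded up, and minus for the rest. Call $\T:=(\bar a,\bar b,w)$ the {\it type} of $m$, and define $\T^*$ in the same way.

\begin{lemma}\label{agree}
If $\T$ is constructed from $p$ and $\T^*$ from $p'$, then
\[ \E|\T-\T^*|\lesssim E(p)+E(p'). \]
\end{lemma}
\begin{proof}
In this proof, $\approx$ refers to the error $E(p)+E(p')$. Condition on $(y,\omega,m^1)$, and let $u_1:=u(m^1)$. The function $(|u-u_1|^2+4^{-r})^{1/2}$ is convex and $1$-Lipschitz. Its Hessian is at least $\frac132^r\,\mathrm{Id}$ where $|u-u_1|\leq2^{-r}$. Sum these functions with weights $p_r$ and add them to the functions provided by Lemma \ref{forms}(a) for $G^*$. By \eqref{mass} and monotone convergence,
\[ \int\det\big(G^*+\tfrac13p_{r_1}2^{r_1}\mathrm{Id}\big)\,du\lesssim1, \]
where the integral is over the fiber of $U$ above $y$. Since $h(u\,|\,y,\omega,m^1)=h(u\,|\,y,\omega)\geq\E\beta-C$, Jensen's inequality gives
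\[ \E\log\det\big(G^*+\tfrac13p_{r_1}2^{r_1}\mathrm{Id}\big)\leq-\E\beta+C. \]
On the other hand, $\log\det G^*\approx-\beta$ by the mirror image of \eqref{tight}. Subtracting and keeping one eigenvalue shows that
\[ \E\log\big(1+\tfrac13p_{r_1}2^{r_1+b_1^*}\big)\lesssim E(p)+E(p'). \]
As $r_1\approx-b_1$ and $\log p_{r_1}\approx0$, the positive part of $b_1^*-b_1$ is $\approx0$. By symmetry, so is the positive part of $a_1-a_1^*$.

Now \eqref{tight} and its mirror image give
\[ \bar a\approx\frac\alpha{d_L},\qquad \bar b\approx\frac\beta{d_R}-\delta,\qquad \bar a^*\approx\frac\alpha{d_L}-\delta,\qquad \bar b^*\approx\frac\beta{d_R}. \]
Hence, by \eqref{shape},
\[ b_1^*-b_1\approx\delta+w^*-w,\qquad a_1-a_1^*\approx\delta+w-w^*. \]
The two right sides have positive parts $\approx0$, and their sum has expectation $2D\geq0$. So both are $\approx0$. Thus $\delta\approx0$ and $w\approx w^*$, which proves the lemma.
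\end{proof}

\begin{lemma}\label{types}
Let $\n\in\Z^3$ be the integer part of the type $\T$ constructed from $p$. Then $H(\n)\lesssim\log E(p)$.
\end{lemma}
\begin{proof}
Write $[X]:=X(m)-X(m^1)$. By \eqref{tight},
\[ (d_L+\ell)\bar a+\ell\bar b\approx\alpha+\nu=-\log\rho_R(y), \]
and $m,m^1$ have the same $y$. Together with \eqref{tight}, \eqref{farend}, and \eqref{shape}, this gives
\[ (d_L+\ell)[\bar a]+\ell[\bar b]\approx0,\qquad [\bar b]+[w]\approx0,\qquad [\bar a]\pm[w]\approx0, \]
where the sign is random. For either sign this linear system is invertible, because $d_L+\ell\neq\pm\ell$. Therefore $[\T]\approx0$.

A random vector $N\in\Z^3$ satisfies $H(N)\lesssim\log(2+\E|N|)$. In particular $H(\n)<\infty$. By conditional independence,
\[ H(\n\,|\,y)\leq H(\omega)+H(\n\,|\,y,\omega,m^1)\leq C+H([\n])\lesssim\log E(p). \]
Symmetrically, $H(\n^*\,|\,x)\lesssim\log E(p)$. Lemma \ref{agree} with $p'=p$ then gives
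\[ H(\n\,|\,x)\leq H(\n^*\,|\,x)+H(\n-\n^*)\lesssim\log E(p). \]
Lemma \ref{expand} completes the proof.
\end{proof}

It remains to adapt the scale distribution to the law of the type. Choose $p$ with $E(p)$ at most twice the infimum, and let $\n=(\n_1,\n_2,\n_3)$ be as in Lemma \ref{types}. Let $R_1,\ldots,R_4$ be the random integers $-(\n_1\pm\n_3)$ and $-(\n_2\pm\n_3)$. Define $p'$ by normalizing the sequence
\[ 10\cdot\chi_{\{0\}}(r)+\sum_{k=1}^4\E\,(1+|r-R_k|)^{-2},\qquad r\geq0. \]
Its sum lies between $10$ and $20$, and $p'$ is a scale distribution. If $P$ is the probability mass function of $\n$, then for all $r$ and $k$, almost surely,
\begin{equation} \log\frac1{p'_r}\leq C+\log\frac1{P(\n)}+2\log(1+|r-R_k|). \label{code}\end{equation}

Run both constructions with $p'$. By Lemma \ref{agree}, both new types are within $O(E(p)+E(p'))$ of $\n$ in $L^1$. By \eqref{tight} and \eqref{shape}, each new scale $r_j$, starred or not, is then within the same distance of one of the $R_k$. Taking expectations in \eqref{code} and using Lemma \ref{types} gives
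\[ E(p')\lesssim H(\n)+\log\big(E(p)+E(p')\big)\lesssim\log\big(E(p)+E(p')\big). \]
Since $E(p)\leq2E(p')<\infty$, this forces $E(p')\lesssim1$. Hence $D\leq C$, which proves Theorem \ref{endpointthm} for rigid $Q$.

\subsection{One-dimensional fibers}

This case needs only an entropy version of the usual inflation argument \cite{christ}. By symmetry, assume $d_R=1$. By Section \ref{linalg}, $Q(\cdot,1)$ is then invertible, so $d_L=\ell$. Let $m'$ be a conditionally independent copy of $m$ given $y$. For fixed $x$ and $u'$, the equation $\phi(x',t)=\phi(x,t)$ determines $z'$ as a function of $t$. By \eqref{chord},
\[ \partial_tz'=-(u'-u)\big(Q(\cdot,1)+O(\eps)\big). \]
For small $\eps$, the map $t\mapsto z'$ is therefore injective on $\{|t|\leq\eps\}$, with Jacobian comparable to $|u'-u|^\ell$.

The logarithmic Hardy--Littlewood--Sobolev inequality \cite{cl} states that $h(\xi)\leq\E\log|\xi-\xi'|+C$ for independent copies of a bounded real variable with finite entropy. Applying it conditionally on $y$ gives
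\begin{align*}
2h(x)\geq h(x,x')&\geq h(m)+h(u\,|\,y)+\ell\,\E\log|u-u'|-C\\
&\geq h(m)+(1+\ell)\,\E\beta-C.
\end{align*}
Since $h(x)=\E(\beta+\nu)$ and $h(m)=\E(\alpha+\beta+\nu)$, this says that $D\leq C$. The proof of Theorem \ref{endpointthm} is complete.

\subsection{Stable tensors and the model cases}\label{examplesec}

{\it Stable tensors.} Suppose $Q\neq0$ has closed orbit and finite stabilizer, and let $(a,b,c)$ be admissible with $\Gamma\leq0$. Subtract the means to obtain $a',b',c'$. Then $a_i'+b_j'-c_k'\leq\Gamma\leq0$ whenever $Q_{ijk}\neq0$. The corresponding one-parameter subgroup multiplies $Q_{ijk}$ by $R^{a_i'+b_j'-c_k'}$, so it carries $Q$ to a limit as $R\to\infty$. This limit lies in the orbit and is fixed by the subgroup. Hence $a',b',c'$ vanish and $\Gamma=0$. So $Q$ is nondegenerate and rigid.

The model cases follow from a standard moment map computation.

\begin{lemma}\label{balanced}
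Suppose the three spaces have inner products such that, in all orthonormal bases, each of the sums $\sum_{jk}Q_{ijk}^2$, $\sum_{ik}Q_{ijk}^2$, $\sum_{ij}Q_{ijk}^2$ is positive and independent of the remaining index. Then $Q$ is nondegenerate. Each critical weight lists the eigenvalues of symmetric operators $A_1,A_2,A_3$ satisfying
\begin{equation} Q(A_1\tau,\upsilon)+Q(\tau,A_2\upsilon)=A_3Q(\tau,\upsilon). \label{derivation}\end{equation}
\end{lemma}
\begin{proof}
Applying the Gram--Schmidt process in order of decreasing weight preserves admissibility, so the bases may be assumed orthonormal. Then
\[ \Gamma\sum Q_{ijk}^2=\sum Q_{ijk}^2\,(c_k-a_i-b_j)\geq0. \]
Equality forces $a_i+b_j=c_k$ whenever $Q_{ijk}\neq0$, which is \eqref{derivation} for the diagonal operators.
\end{proof}

Let $Q(\tau,\upsilon)$ be the orthogonal projection of $\tau\otimes\upsilon$ onto one of three spaces: the symmetric tensors over $\R^2$, the symmetric tensors over $\C^2$, or the trace-free symmetric tensors over $\R^3$. The first two sums in Lemma \ref{balanced} are constant by orthogonal or unitary invariance. The third is a fixed multiple of $|\zeta_k|^2$. So the lemma applies.

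{\it The symmetric product over $\R^2$ and $\C^2$.} Over $\C$, the antilinear parts of $A_1,A_2,A_3$ contribute terms of three distinct homogeneities to \eqref{derivation}, none of them complex bilinear, so these parts vanish. Over either field, the symmetry of $Q$ then gives $Q((A_1-A_2)\tau,\upsilon)=Q(\tau,(A_1-A_2)\upsilon)$. Viewing $Q$ as the product of linear forms and using unique factorization shows that $A_1-A_2$ is scalar. Hence $a-\bar a$ and $b-\bar b$ both equal $(w,-w)$ over $\R$, or $(w,w,-w,-w)$ over $\C$, up to order. Thus $Q$ is rigid.

{\it The harmonic tensor.} The kernel of $Q$ on $\R^3\otimes\R^3$ consists of the skew matrices plus multiples of the identity. By \eqref{derivation}, it is preserved by $X\mapsto A_1X+XA_2$. Taking $X=\mathrm{Id}$ shows that $A_1+A_2$ is scalar. For skew $X$, the commutator $A_1X-XA_1$ then lies in the kernel. It is also symmetric and trace-free, so it vanishes. Thus $A_1$ and $A_2$ are scalar, and $Q$ is rigid.

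\begin{proof}[Proof of Theorem \ref{modelthm}]
For \eqref{conv}, the curvature tensor is $\pm D^2\Phi$. In each case it is linearly equivalent to one of the three tensors just considered. Here $\theta_L=\theta_R=n/(n+\ell)$, so Theorem \ref{endpointthm} gives the estimate for $x$ in a unit cube. Translation invariance and $\theta_L+\theta_R\geq1$ allow summation over cubes by H\"older's inequality.
\end{proof}

{\it The hypotheses of \cite{g16}.} In Theorem 2 of that paper, $(d_L,d_R,\ell)=(2,2,3)$. Its hypothesis says that $Q$ maps $\R^2\otimes\R^2$ onto $\R^3$ and that $Q(\tau,\upsilon)\neq0$ for nonzero $\tau,\upsilon$. The kernel is then spanned by a tensor of rank two, which equals $\tau_1\otimes\upsilon_2-\tau_2\otimes\upsilon_1$ in suitable bases. So $Q$ is equivalent to the symmetric product over $\R^2$, and Theorem \ref{endpointthm} gives the vertex $(\frac58,\frac58)$.

In Theorem 3 of \cite{g16}, $d_L=1$ and $Q(1,\cdot)$ is invertible. For any admissible weight, a nonzero term of its determinant gives a permutation $\pi$ with $a_1+b_j\leq c_{\pi(j)}$ for all $j$. Hence $\Gamma\geq0$, and Theorem \ref{endpointthm} gives the vertex $(\frac{d_R+1}{d_R+2},\frac2{d_R+2})$.

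\end{document}
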